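\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\h}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Crossing symmetry and conformal field theory}
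\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a unitary solution of the four-point crossing equation with discrete spectrum extends to a conformal field theory in the sense of Segal, with trace class operators in every genus, if and only if its torus one-point functions are modular. Neither rationality nor any growth condition is assumed. In particular, the existence theorem for the abelian WZW-model extends to the non-abelian WZW-models and to all unitary rational theories. The proof rests on a Harnack inequality for four-point functions. The same estimate shows that every unitary vertex operator algebra is strongly local.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

This paper determines which unitary conformal field theories with discrete spectrum exist in the sense of Segal \cite{Seg}, that is, as projective representations of the complex cobordism category by trace class operators. Posthuma \cite{Pos} constructed such a theory, the abelian WZW-model, for every compact torus and even level. His proof uses Heisenberg groups and is confined to the abelian case. We show that two conditions, both necessary, suffice in general. One is the crossing equation for four-point functions on the sphere, and the other is the modularity of one-point functions on the torus. Theorem \ref{main} is a bijection between unitary solutions of these two conditions and unitary conformal field theories. It applies to the WZW-model of every compact, simple, simply connected group at every level, and more generally to all unitary rational theories (Theorem \ref{rational}).

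That the two conditions should suffice was argued by Sonoda \cite{Son} and by Moore and Seiberg \cite{MS}. Their argument compares pants decompositions and takes for granted that the resulting sums over states converge. The rigorous results known to us are of three kinds. First, particular models have been constructed, among them free fermions \cite{Seg,Ten17}, tori \cite{Seg,Pos} and, with continuous spectrum, Liouville theory \cite{GKRV}. Second, for rational vertex operator algebras, Huang and Kong \cite{HK07,HK10} constructed full theories in genus zero and one. In higher genus their conformal blocks factorize \cite{DGT}, can be sewn convergently \cite{Gui20}, and form a modular functor \cite{DW}. These results rely on $C_2$-cofiniteness and do not deal with operators on Hilbert spaces. Third, and closest to our estimate, Henriques and Tener \cite{HTb} obtained bounded operators in genus zero, together with the trace class condition, from any conformal net. They also announce a construction of full theories from nets. Whether every unitary vertex operator algebra gives a net is a conjecture of \cite{CKLW}. It was recently proved in the strongly rational case \cite{OAI}, and reduced in general to the boundedness of certain explicit operators \cite{HTc}.

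Our main analytic result, Theorem \ref{pants}, says that crossing and unitarity alone make the amplitude of every pair of pants a nuclear tensor. To prove it we sum a reflection symmetric four-point function over all external states of energy at most $\Lambda$. The sum is a squared norm in both channels. Since annuli act by bounded operators, each channel makes it monotone in the cross ratio, up to a factor $e^{o(\Lambda)}$, and the two directions are opposite. The sum is therefore essentially independent of the cross ratio. Near a degenerate cross ratio only intermediate states of energy much smaller than $\Lambda$ contribute, and this gives a recursion that forces subexponential growth. The idea of bounding heavy states by light ones through the crossing equation is familiar from the bootstrap; we were guided by its use for hyperbolic surfaces in \cite{Adv}. The representation of the semigroup of annuli, our only serious analytic input, is taken from \cite{HTa}. As a by-product we verify the criterion of \cite{HTc}, which proves the conjecture of \cite{CKLW} (Theorem \ref{nets}).

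Two limitations should be stated. We obtain projective functors, and the central charge is read off from the action of annuli; we do not identify the resulting central extension with a power of the determinant line, as is done for tori in \cite{Pos}. Also, although Theorems \ref{pants} and \ref{main} are independent of the recent preprints \cite{OAI,HTc}, the two applications use them where indicated.

\subsubsection*{\textbf{Outline of the paper}}
Section \ref{sphere} formulates the crossing equation and shows that a four-point function can be cut along any smooth curve. Section \ref{estimate} proves the estimate for pairs of pants. In section \ref{cft} we construct the conformal field theory, and then turn to rational theories and to conformal nets. The appendix collects what we need about annuli.

\section{Correlation functions on the sphere}
\label{sphere}

\subsection{State spaces}
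We write $\D$ for the closed unit disc. A univalent map on $\D$ is a holomorphic embedding that is smooth up to the boundary. We will often use the maps
\[
I(z)=1/z,\qquad \iota(z)=1/\bar z,\qquad \kappa(z)=-\bar z .
\]
Inner products are antilinear in the first variable. The symbol $\doteq$ denotes equality up to a nonzero factor which may depend on the surfaces involved, but not on the vectors or insertions.

\begin{definition}
A \emph{state space} of central charge $(c,\bar c)$ is a pre-Hilbert space $F$ with two commuting unitary representations $L_n,\bar L_n$ of the Virasoro algebra, of central charges $c$ and $\bar c$, and an antiunitary involution $\theta$ commuting with both, such that:
\begin{itemize}
\item[$i)$] $L_0$ and $\bar L_0$ are diagonalizable, and $L_0-\bar L_0$ has integer eigenvalues,
\item[$ii)$] for every $\Lambda$, the eigenvectors of $D:=L_0+\bar L_0$ with eigenvalue at most $\Lambda$ span a finite dimensional space $F_\Lambda$,
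\item[$iii)$] $F_0$ is spanned by a unit vector $\Omega=\theta\Omega$.
\end{itemize}
\end{definition}

Nothing is assumed about the growth of $\dim F_\Lambda$. Let $\h$ be the completion of $F$, equipped also with the symmetric bilinear form $(a,b):=\langle\theta a,b\rangle$. We fix an orthonormal basis $e_i=\theta e_i$ of $F$ consisting of eigenvectors of $L_0$ and $\bar L_0$, with eigenvalues $h_i,\bar h_i\geq0$, and put $\Delta_i=h_i+\bar h_i$.

For a vector field $v=\sum v_nz^{n+1}\partial_z$ put $T(v)=\sum(v_nL_n+\bar v_n\bar L_n)$. If $v$ is holomorphic and vanishes at $0$, then $T(v)$ preserves each $F_\Lambda$. These operators integrate to a representation $R$ of the group of germs of biholomorphic maps fixing $0$, with $R(\alpha z)=\alpha^{L_0}\bar\alpha^{\bar L_0}$, cf.\ \cite{Hua}. Appendix \ref{annuli} recalls the bounded operators $\pi(A)$ attached to annuli, and the operators $\pi(f)$ attached to univalent maps $f:\D\to\D$.

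\subsection{The crossing equation}
A \emph{chart} on a Riemann surface is the germ $\phi$ at $0\in\C$ of a holomorphic embedding; its centre is $\phi(0)$. An \emph{insertion} is a symbol $\phi[a]$ with $a\in F$, subject to the relation $(\phi\circ f)[a]=\phi[R(f)a]$. The insertions at a given centre form a vector space isomorphic to $F$. A holomorphic embedding $g$ sends $\phi[a]$ to $(g\circ\phi)[a]$. An antiholomorphic one sends it to $\phi'[\theta a]$, where $\phi'(z)=g(\phi(\bar z))$.

\begin{definition}
\label{crossing}
A \emph{unitary solution of the crossing equation} on $F$ is a symmetric multilinear function $G(\ba_1,\ba_2,\ba_3,\ba_4)$ of four insertions at distinct points of $\PP$, real analytic along real analytic families of charts, with the following properties.
\begin{itemize}
\item[$i)$] (Vacuum) $G$ does not depend on the position of an insertion of $\Omega$. Omitting such insertions from the notation, $G(z[a],I[b])=(a,b)$.
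\item[$ii)$] (Covariance) $G$ is invariant under M\"obius transformations, and is complex conjugated by antiholomorphic ones.
\item[$iii)$] (Ward identity) For insertions $\ba,\bb$ in $\C$ consider the formal sum
\[
\xi(\ba,\bb):=\sum_iG(\ba,\bb,I[e_i])\,e_i .
\]
If $g_t$ is the local flow of a polynomial vector field $v$, then the derivative of $\xi(g_t\ba,g_t\bb)$ at $t=0$ is $T(v)\xi(\ba,\bb)$.
\item[$iv)$] (Operator product expansion) For insertions in the interior of $\D$,
\[
G(\ba,\bb,I\ba',I\bb')=\big(\xi(\ba,\bb),\xi(\ba',\bb')\big),
\]
the right hand side being a convergent sum over the eigenvalues of $D$.
\end{itemize}
\end{definition}

The crossing equation proper is the combination of $iv)$ with the symmetry of $G$.

\begin{example}
\label{voa}
A unitary vertex operator algebra $V$ with $V_0=\C\Omega$ is a state space with $\bar L_n=0$. Its rational functions $(\Omega,Y(a_1,z_1)\cdots Y(a_4,z_4)\Omega)$, with $a_\nu$ inserted in the chart $z_\nu+z$, satisfy Definition \ref{crossing}, cf.\ \cite{FHL,CKLW}. So do the correlation functions of a conformal full field algebra \cite{HK07} on a state space, provided that $(\,,\,)$ is invariant and $\theta Y(a,z)b=Y(\theta a,\bar z)\theta b$. This is the notion of unitarity used in \cite{AMT}. In that case $iv)$ is the convergence axiom of \cite{HK07}.
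\end{example}

From now on we fix a unitary solution $G$. The next lemma, and the vectors $\xi_U$ defined after it, have counterparts for vertex operator algebras in \cite[\S3]{HTc}.

\begin{lemma}
\label{cov}
For insertions in the interior of $\D$, the vector $\xi(\ba,\bb)$ lies in $\h$ and depends real analytically on the charts. One has
\begin{equation}
\label{gram}
\langle\xi(\ba,\bb),\xi(\ba',\bb')\rangle=G(\iota\ba,\iota\bb,\ba',\bb'),
\end{equation}
and for every univalent $f:\D\to\D$,
\begin{equation}
\label{univ}
\pi(f)\xi(\ba,\bb)=\xi(f\ba,f\bb).
\end{equation}
\end{lemma}
\begin{proof}
By covariance, complex conjugation of the insertions changes $\xi$ into $\theta\xi$. Property $iv)$ therefore gives \eqref{gram}, and in particular $\|\xi\|<\infty$. A map into a Hilbert space whose Gram kernel is real analytic is itself real analytic. Invariance under dilations gives $\xi(r\ba,r\bb)=r^D\xi(\ba,\bb)$, so $\xi$ is even real analytic with values in the domain of $D$. By the energy bound \eqref{energy}, the Ward identity extends from polynomials to all holomorphic vector fields on $\D$ that are smooth up to the boundary.

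Choose a family $h_t$ of univalent maps from $h_0=f$ to $h_1=\mathrm{id}$ as in \S\ref{univalent}, with vector fields $X_t=-\dot h_t/h_t'$. The maps $g_t=h_t^{-1}\circ f$ satisfy $\dot g_t=X_t\circ g_t$. Hence $\eta_t=\xi(g_t\ba,g_t\bb)$ solves $\dot\eta_t=T(X_t)\eta_t$, and $\eta_1=\pi(f)\eta_0$.
\end{proof}

\subsection{Discs and pairs of pants}
A \emph{surface} will mean a compact Riemann surface each of whose boundary circles has a smooth, orientation preserving parametrization $\gamma$. Two such circles are sewn by identifying $\gamma(z)$ with $\gamma'(1/z)$.

Let $U$ be a surface that is a disc, and choose a biholomorphic map $g:U\to\D$. This presents $U$ as $\sigma\cup\D$ for a diffeomorphism $\sigma$ of the circle. For insertions in the interior of $U$ put
\[
\xi_U(\ba,\bb):=\pi(\sigma)\xi(g\ba,g\bb),
\]
with $\pi(\sigma)$ unitary. By \eqref{univ} this is independent of $g$, up to a phase. If $A$ is an annulus, uniformizing $A\cup U$ gives $A\cup\sigma=\sigma'\cup A_f$ with $f$ univalent. So \eqref{univ} also gives
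\begin{equation}
\label{attach}
\xi_{A\cup U}(\ba,\bb)\doteq\pi(A)\xi_U(\ba,\bb).
\end{equation}

\begin{proposition}
\label{cut}
Suppose that $\PP$ is obtained by sewing two discs $U$ and $U'$. For insertions $\ba,\bb$ in the interior of $U$ and $\ba',\bb'$ in the interior of $U'$,
\[
G(\ba,\bb,\ba',\bb')\doteq\big(\xi_U(\ba,\bb),\xi_{U'}(\ba',\bb')\big).
\]
\end{proposition}
\begin{proof}
After a M\"obius transformation, the interiors of $U$ and $U'$ contain the discs $B=r\D$ and $B'=I(r\D)$ for some $r<1$. Write $U=A\cup B$ and $U'=A'\cup B'$. The annulus $A'^{\,t}\cup A$ is $\{r\leq|z|\leq1/r\}$, so $\pi(A')^t\pi(A)\doteq r^{2D}$. For insertions in $B$ and $B'$, equation \eqref{attach} shows that the right hand side is a fixed nonzero multiple of
\[
\big(r^D\xi_B(\ba,\bb),r^D\xi_{B'}(\ba',\bb')\big)=\big(\xi(\ba,\bb),\xi(I\ba',I\bb')\big)=G(\ba,\bb,\ba',\bb').
\]
Both sides are real analytic in the centres, which range over a connected configuration space. The identity therefore holds throughout, with the same factor.
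\end{proof}

Sewing a copy of $\D$ to each boundary circle of a surface $\Sigma$ produces a closed Riemann surface, together with univalent maps $\phi_\nu$ from $\D$ into it that have disjoint images. We call these the \emph{caps} of $\Sigma$. If $\Sigma$ is connected, of genus zero, and has $n\leq4$ boundary circles, put
\[
G_\Sigma(a_1,\dots,a_n):=G(\phi_1[a_1],\dots,\phi_n[a_n]).
\]
Let $P$ be a pair of pants, and let $U$ be the disc obtained by sewing in its first two caps. Since $\xi(z[a],\Omega)=a$, Proposition \ref{cut} gives
\begin{equation}
\label{threept}
G_P(a_1,a_2,a_3)\doteq\big(\xi_U(\phi_1[a_1],\phi_2[a_2]),a_3\big).
\end{equation}
In the same way, $G_A(a_1,a_2)\doteq(\pi(A)a_1,a_2)$ for a thick annulus $A$.

\section{Boundedness of the pair of pants}
\label{estimate}

Let $\h^{\hat\otimes n}$ be the projective tensor power of $\h$. It consists of the absolutely convergent sums of product vectors, and embeds in the Hilbert tensor power. This section is devoted to the following result.

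\begin{theorem}
\label{pants}
For any unitary solution of the crossing equation, $r^D$ is trace class for all $r<1$. For every pair of pants $P$ there is a vector $\Psi_P\in\h^{\hat\otimes3}$ with
\[
(\Psi_P,a_1\otimes a_2\otimes a_3)=G_P(a_1,a_2,a_3).
\]
\end{theorem}

Below, $C$ denotes a constant that may change from line to line and never depends on the cutoffs $\Lambda\geq0$.

\subsection{The two channels}
Let $Q=\{|z|<1,\ \re z>0\}$. Its two sides are fixed by the commuting reflections $\iota$ and $\kappa$. The involution $m(z)=(1-z)/(1+z)$ preserves $Q$ and satisfies $m\iota=\kappa m$. For a chart $\psi$ centred in $Q$ write $\be_i=\psi[e_i]$, and define the finite quantities
\[
N(\psi,\Lambda):=\sum_{\Delta_i,\Delta_j\leq\Lambda}\|\xi(\be_i,\kappa\be_j)\|^2,\qquad
N'(\psi,\Lambda):=\Big\|\sum_{\Delta_i\leq\Lambda}\xi(\be_i,\kappa\be_i)\Big\|^2 .
\]

\begin{lemma}
\label{channels}
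These quantities have the following properties.
\begin{itemize}
\item[$i)$] $N'(\psi,\Lambda)=N(m\circ\psi,\Lambda)$.
\item[$ii)$] Let $0<s\leq1$ and let $g:s\D\to\D$ be univalent with $g(0)=0$. Then $N(\psi\circ g,\Lambda)\leq Cs^{-4\Lambda}N(\psi,\Lambda)$, and likewise for $N'$.
\item[$iii)$] Let $f:\D\to\D$ be univalent, with $f\kappa=\kappa f$ and $f(Q)\subset Q$. Then $N(f\circ\psi,\Lambda)\leq CN(\psi,\Lambda)$, and likewise for $N'$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{gram} and the symmetry of $G$,
\[
N=\sum_{i,j}G(\be_i,\kappa\be_j,\iota\be_i,\iota\kappa\be_j),\qquad
N'=\sum_{i,j}G(\be_i,\iota\be_j,\kappa\be_i,\iota\kappa\be_j).
\]
Conjugation by $m$ interchanges $\iota$ and $\kappa$, so $i)$ follows from M\"obius invariance.

For $ii)$, note that $N$ is the squared Hilbert--Schmidt norm of a linear map $F_\Lambda\otimes F_\Lambda\to\h$. Replacing $\psi$ by $\psi\circ g$ composes this map with $R(g)\otimes\theta R(g)\theta$. The operator $R(g)=\pi(g(s\,\cdot))s^{-D}$ preserves $F_\Lambda$ and has norm at most $Cs^{-\Lambda}$ there. This proves the claim for $N$, and $i)$ gives it for $N'$.

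Finally, $iii)$ follows from \eqref{univ}, with $C=\|\pi(f)\|^2$.
\end{proof}

\subsection{A Harnack inequality}
The function $K(z)=z/(1-z^2)$ commutes with $\kappa$. It maps the open unit disc biholomorphically onto the starlike domain $\C\setminus\{iy:y\in\R,\ |y|\geq\frac12\}$, and it maps $Q$ onto the right half plane. For $0<x<1$, the map
\begin{equation}
\label{psix}
\psi_x(z):=K^{-1}\Big(K(x)\frac{1+z}{1-z}\Big)
\end{equation}
is therefore the Riemann map of the open disc onto $Q$ with $\psi_x(0)=x$ and $\psi_x'(0)>0$. Put $N_x(\Lambda)=N(\psi_x,\Lambda)$. We have $m(\psi_x(z))=\psi_{m(x)}(-z)$, and $R(-z)$ only changes signs of the $e_i$. Hence
\begin{equation}
\label{swap}
N'(\psi_x,\Lambda)=N_{m(x)}(\Lambda).
\end{equation}

\begin{proposition}
\label{harnack}
For all $x,y\in(0,1)$ and $\ep>0$ one has $N_x(\Lambda)\leq Ce^{\ep\Lambda}N_y(\Lambda)$.
\end{proposition}
\begin{proof}
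Suppose first that $x<y$, and put $s=e^{-\ep/4}$. For $x/y<r<1$ define
\[
f(z)=K^{-1}\Big(\frac{K(x)}{K(ry)}K(rz)\Big).
\]
Since $0<K(x)/K(ry)<1$, this is a univalent map $\D\to\D$. It commutes with $\kappa$, maps $Q$ into $Q$, and sends $y$ to $x$. Any given compact subset of $Q$ lies in $f(Q)$ once $r$ is close enough to $1$, because $K(rQ)$ exhausts the right half plane. Fix $r$ so that $\psi_x(s\D)\subset f(Q)$. Then $g=\psi_y^{-1}\circ f^{-1}\circ\psi_x$ is a univalent map $s\D\to\D$ fixing $0$, and $\psi_x=f\circ\psi_y\circ g$. Parts $ii)$ and $iii)$ of Lemma \ref{channels} give
\[
N(\psi_x,\Lambda)\leq Ce^{\ep\Lambda}N(\psi_y,\Lambda),\qquad N'(\psi_x,\Lambda)\leq Ce^{\ep\Lambda}N'(\psi_y,\Lambda).
\]
The first inequality is the claim for $x<y$. By \eqref{swap}, the second is the claim for the pair $m(x)>m(y)$. Since $m$ is an order reversing bijection of $(0,1)$, this covers all remaining cases.
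\end{proof}

\subsection{The growth estimate}
Put $M(\Lambda):=N_{1/2}(\Lambda)$. This function is nondecreasing, and $M(0)=1$. For a pair of pants $P$ define
\[
S_P(\Lambda_1,\Lambda_2):=\sum_{\Delta_i\leq\Lambda_1}\ \sum_{\Delta_j\leq\Lambda_2}\ \sum_l|G_P(e_i,e_j,e_l)|^2 .
\]

\begin{lemma}
\label{cs}
For every pair of pants $P$ and every $\ep>0$,
\[
S_P(\Lambda_1,\Lambda_2)\leq Ce^{\ep(\Lambda_1+\Lambda_2)}M(\Lambda_1)^{1/2}M(\Lambda_2)^{1/2}.
\]
\end{lemma}
\begin{proof}
Identify the disc $U$ of \eqref{threept} biholomorphically with $\D$. By \eqref{threept} and \eqref{gram},
\[
S_P(\Lambda_1,\Lambda_2)=C\sum_{\Delta_i\leq\Lambda_1}\sum_{\Delta_j\leq\Lambda_2}G\big(\phi_1[e_i],\iota\phi_1[e_i],\phi_2[e_j],\iota\phi_2[e_j]\big).
\]
Choose a smooth crosscut of $\D$ that separates $\phi_1(\D)$ from $\phi_2(\D)$ and is radial near its ends. Together with its image under $\iota$ it forms a smooth Jordan curve, which divides $\PP$ into two $\iota$-invariant discs $U_\nu\supset\phi_\nu(\D)$. Proposition \ref{cut} and the Cauchy--Schwarz inequality give
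\[
S_P(\Lambda_1,\Lambda_2)\leq C\|\eta_1\|\,\|\eta_2\|,\qquad
\eta_\nu:=\sum_{\Delta_i\leq\Lambda_\nu}\xi_{U_\nu}\big(\phi_\nu[e_i],\iota\phi_\nu[e_i]\big).
\]
Every antiholomorphic involution of a disc is conjugate to $\kappa$. So there is a biholomorphic map $u:U_\nu\to\D$ with $u\iota=\kappa u$. Composing with an automorphism of $\D$ that commutes with $\kappa$, we arrange that $x=u(\phi_\nu(0))$ lies in $(0,1)$. The set $\phi_\nu(\D)$ misses the fixed points of $\iota$, so $u$ maps it into $Q$. Hence $u\circ\phi_\nu=\psi_x\circ g$ with $g:\D\to\D$ univalent and $g(0)=0$. Lemma \ref{channels} $ii)$ with $s=1$, equation \eqref{swap} and Proposition \ref{harnack} now give
\[
\|\eta_\nu\|^2=N'(\psi_x\circ g,\Lambda_\nu)\leq CN_{m(x)}(\Lambda_\nu)\leq Ce^{2\ep\Lambda_\nu}M(\Lambda_\nu).\qedhere
\]
\end{proof}

\begin{proposition}
\label{growth}
$\log M(\Lambda)=o(\Lambda)$ as $\Lambda\to\infty$.
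\end{proposition}
\begin{proof}
Fix $0<\ep\leq1/16$ and put $s=e^{-\ep}$. By \eqref{psix} we can choose $x$ so small that $|\psi_x|<1/2$ on $s\D$. Then $\psi(z):=2\psi_x(sz)$ is a univalent map $\D\to Q$. Let $P$ be the pair of pants with caps $\psi(z)$, $\kappa(\psi(\bar z))$ and $I(z)$. Let $P'$ be the same surface with the last two caps interchanged.

We apply Proposition \ref{harnack}, then Lemma \ref{channels} $ii)$ with $g(z)=z/s$, and finally the identity $\xi(\frac12\ba,\frac12\bb)=2^{-D}\xi(\ba,\bb)$, where $\frac12$ denotes the dilation. This gives
\[
\begin{split}
M(\Lambda)&\leq Ce^{\ep\Lambda}N_x(\Lambda)\leq Ce^{5\ep\Lambda}N(\tfrac12\psi,\Lambda)\\
&=Ce^{5\ep\Lambda}\sum_{\Delta_i,\Delta_j\leq\Lambda}\sum_l4^{-\Delta_l}|G_P(e_i,e_j,e_l)|^2 .
\end{split}
\]
The terms with $\Delta_l\leq8\ep\Lambda$ contribute at most $S_{P'}(\Lambda,8\ep\Lambda)$ to the sum. The others contribute at most $e^{-8\ep\Lambda}S_P(\Lambda,\Lambda)$. By Lemma \ref{cs},
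\[
M(\Lambda)\leq Ce^{7\ep\Lambda}M(\Lambda)^{1/2}M(8\ep\Lambda)^{1/2}+Ce^{-\ep\Lambda}M(\Lambda).
\]
Since $M(\Lambda)$ is finite, the last term can be absorbed into the left hand side for large $\Lambda$. For such $\Lambda$ we obtain
\[
M(\Lambda)\leq Ce^{14\ep\Lambda}M(8\ep\Lambda).
\]
As $8\ep\leq1/2$, iteration gives $\log M(\Lambda)\leq28\ep\Lambda+O(\log\Lambda)$. Finally, $\ep$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pants}]
By Lemma \ref{cs} and Proposition \ref{growth},
\begin{equation}
\label{subexp}
S_P(\Lambda,\Lambda)\leq e^{o(\Lambda)}\quad\text{for every pair of pants }P.
\end{equation}
For $r<1$, take the caps $rz$, $I(rz)$ and a small disc around $1$. Then $G_P(e_i,e_i,\Omega)=r^{2\Delta_i}$, so $r^{4\Lambda}\dim F_\Lambda\leq e^{o(\Lambda)}$. Letting $r\to1$ gives $\dim F_\Lambda\leq e^{o(\Lambda)}$, which is the trace class condition.

Now let $P$ be arbitrary. Enlarge its caps to disjoint smooth discs, and let $P'$ be the pair of pants whose caps $\phi'_\nu$ are Riemann maps onto these discs, with the same centres. There are $s<1$ and univalent maps $g_\nu:\D\to\D$ fixing $0$ such that $\phi_\nu(z)=\phi'_\nu(sg_\nu(z))$. Thus
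\[
G_P(a_1,a_2,a_3)=G_{P'}\big(s^D\pi(g_1)a_1,\,s^D\pi(g_2)a_2,\,s^D\pi(g_3)a_3\big).
\]
By \eqref{subexp} and the bound on $\dim F_\Lambda$, the series
\[
\sum_{i,j,l}s^{\Delta_i+\Delta_j+\Delta_l}\,G_{P'}(e_i,e_j,e_l)\;e_i\otimes e_j\otimes e_l
\]
converges absolutely. Applying the bounded operators $\pi(g_\nu)^t$ to its three factors gives $\Psi_P$.
\end{proof}

\section{Conformal field theory}
\label{cft}

\subsection{Definitions}
Contracting two factors of $\h^{\hat\otimes n}$ with the form $(\,,\,)$ is a continuous map to $\h^{\hat\otimes(n-2)}$, and different contractions commute. For a surface $\Sigma$, let $\overline\Sigma$ have the opposite complex structure and the parametrizations $\gamma(\bar z)$.

\begin{definition}[cf.\ \cite{Seg,Pos}]
\label{defcft}
A \emph{unitary conformal field theory} on a state space $F$ assigns a line $\LL_\Sigma\subset\h^{\hat\otimes n}$ to each connected surface $\Sigma$ with $n\geq1$ boundary circles, one tensor factor for each circle. The line depends only on the isomorphism class of $\Sigma$, and:
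\begin{itemize}
\item[$i)$] (Normalization) $\LL_\D=\C\Omega$, and for a thick annulus $A$ the line $\LL_A$ is spanned by $\sum_i\pi(A)e_i\otimes e_i$,
\item[$ii)$] (Sewing) if $\Sigma$ arises by sewing two circles of $\Sigma'$, or one circle of $\Sigma'$ to one of $\Sigma''$, then contraction maps $\LL_{\Sigma'}$, resp.\ $\LL_{\Sigma'}\otimes\LL_{\Sigma''}$, onto $\LL_\Sigma$,
\item[$iii)$] (Unitarity) $\LL_{\overline\Sigma}=\theta^{\otimes n}\LL_\Sigma$,
\item[$iv)$] (Smoothness) $\LL_\Sigma$ varies smoothly in smooth families.
\end{itemize}
\end{definition}

\begin{remark}
Declare some circles incoming, and use $(\,,\,)$ to dualize their factors. Then $\LL_\Sigma$ becomes a line of trace class operators between Hilbert tensor powers of $\h$. Axiom $ii)$ turns into composition and axiom $iii)$ into the adjoint. Disjoint unions are sent to tensor products.

Closed surfaces need no further data. For a closed connected $X$, remove a small disc around a point $p$. The resulting line $\LL_{X,p}$ is independent of the disc, because shrinking the disc acts by an injective operator $\pi(f)^t$. For $p\neq p'$, contraction with $\Omega$ identifies the line of the twice punctured surface with both $\LL_{X,p}$ and $\LL_{X,p'}$. Removing three discs shows that these identifications are transitive. This defines a line $\LL_X$, and pairing with $\Omega$ is the partition function $\LL_X\to\C$. Sewing is compatible with it, as one sees by removing a disc away from the seams. We thus have a smooth projective monoidal $*$-functor on the whole complex cobordism category.
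\end{remark}

Let $G$ be a unitary solution of the crossing equation. For $\tau$ in the upper half plane and $q=e^{2\pi i\tau}$, its torus one-point function is
\[
Z_\tau(a):=\sum_jq^{h_j-c/24}\,\bar q^{\,\bar h_j-\bar c/24}\,G\big(z[e_j],\,e^{2\pi iz}[a],\,I[e_j]\big).
\]
The series converges absolutely by Theorem \ref{pants}.

\begin{definition}
The solution $G$ is \emph{modular} if, for every $\tau$, the linear form $a\mapsto Z_{-1/\tau}(\tau^{-L_0}\bar\tau^{-\bar L_0}a)$ is a nonzero multiple of $Z_\tau$.
\end{definition}

The usual condition \cite{Zhu,HK10} asks that the two forms be equal, and so implies ours.

\subsection{The sewing theorem}
We need one standard geometric fact, a one-dimensional form of the stability theorem in \cite{Ham}.

\begin{lemma}
\label{deform}
Let $\Sigma_t$ be a smooth family of connected surfaces with nonempty boundary, and let $\Sigma^-$ be the complement of a collar in $\Sigma_0$. For $t$ near $0$, the surface $\Sigma_t$ is obtained from $\Sigma^-$ by sewing on smooth families of thick annuli.
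\end{lemma}
\begin{proof}
View the family as complex structures $J_t$ on one smooth surface. Since the boundary is nonempty, the $\bar\partial$-operator on vector fields is surjective, with a right inverse depending smoothly on $t$. Along rays in the parameter space we can therefore solve $\dot J_t+\mathrm{Lie}_{v_t}J_t=0$, smoothly in all parameters. For small $t$ the flow of $v_t$ is defined on $\Sigma^-$. It embeds $\Sigma^-$ holomorphically in $\Sigma_t$, close to the inclusion.
\end{proof}

We can now prove the main result.

\begin{theorem}[``Sewing theorem'']
\label{main}
Let $G$ be a unitary solution of the crossing equation on a state space $F$. There is a unitary conformal field theory on $F$ with $\Psi_P\in\LL_P$ for all pairs of pants $P$ if and only if $G$ is modular. This theory is unique, and every unitary conformal field theory on $F$ comes from exactly one $G$.
\end{theorem}
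\begin{proof}
\emph{Step 1: cutting into pairs of pants.} For a disc $U$ put $\Psi_U=\xi_U(\Omega,\Omega)$, and for a thick annulus put $\Psi_A=\sum\pi(A)e_i\otimes e_i$. Any other connected surface $\Sigma$ with boundary can be cut into pairs of pants along smooth parametrized curves. Contracting the vectors $\Psi_P$ of Theorem \ref{pants} along these curves gives a vector $\Psi_\Sigma\in\h^{\hat\otimes n}$. If the theory exists then $\Psi_\Sigma$ spans $\LL_\Sigma$, which proves uniqueness.

By \eqref{attach} and \eqref{threept}, we have
\begin{equation}
\label{slide}
\Psi_{A\cup P}\doteq\pi(A)\Psi_P
\end{equation}
whenever $A$ is a thick annulus or a diffeomorphism, with $\pi(A)$ acting in the relevant factor. Since $\pi(A)^t\doteq\pi(A^t)$, reparametrizing a curve or moving it across an annulus changes $\Psi_\Sigma$ only by a nonzero factor. An isotopy can be broken up into such moves, since two nearby curves cobound annuli with a common parallel curve. So, up to a factor, $\Psi_\Sigma$ depends only on the isotopy class of the decomposition.

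\emph{Step 2: the two elementary moves.} Let $\Sigma$ be a sphere with four holes. By \eqref{threept} and Proposition \ref{cut}, every decomposition gives
\[
(\Psi_\Sigma,a_1\otimes\dots\otimes a_4)\doteq G_\Sigma(a_1,\dots,a_4).
\]
So any two decompositions give the same vector, up to a nonzero factor.

Next let $\Sigma$ be a torus with one hole, and let $\gamma,\gamma'$ be simple closed curves that meet once. Denote the two resulting vectors by $\Psi_\gamma$ and $\Psi_{\gamma'}$. Write the capped surface as $\C/(\Z+\tau\Z)$, in such a way that the cap $\phi$ is centred at $0$ and $\gamma,\gamma'$ are homologous, up to sign, to $[0,1]$ and $[0,\tau]$. We claim that
\begin{equation}
\label{torus}
(\Psi_\gamma,a)\doteq Z_\tau(R(\phi)a).
\end{equation}
Replacing $\phi(z)$ by $\phi(sz)$ replaces $a$ by $s^Da$ on both sides, so we may assume that the cap is small. In a torus with one hole, a nonseparating simple closed curve is determined up to isotopy by its homology class. We may therefore take $\gamma=\R+\tau/2$. The exponential map identifies the cut surface with the pair of pants whose caps are $q^{1/2}z$, $e^{2\pi i\phi(z)}$ and $I(q^{1/2}z)$. Contracting the first and last factors gives \eqref{torus}.

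After multiplying the torus by $1/\tau$, the same argument gives
\[
(\Psi_{\gamma'},a)\doteq Z_{-1/\tau}\big(\tau^{-L_0}\bar\tau^{-\bar L_0}R(\phi)a\big).
\]
Thus $G$ is modular if and only if $\Psi_\gamma\doteq\Psi_{\gamma'}$ always holds. In particular, modularity is necessary. We assume it in Steps 3 and 4.

\emph{Step 3: sewing and unitarity.} By the theorem of Hatcher and Thurston \cite{HaT,Hat}, any two pants decompositions are connected by isotopies and finitely many of the moves of Step 2. So $\Psi_\Sigma$ is well defined up to a nonzero factor.

Contraction is compatible with sewing, up to nonzero factors. For surfaces of negative Euler characteristic this holds by construction. For discs and annuli sewn to each other it is the semigroup law, and for an annulus sewn to another surface it is \eqref{slide}. By Proposition \ref{cut}, a disc sewn to a pair of pants yields the vector of the resulting annulus. If further pairs of pants are present, this annulus is absorbed into an adjacent one by \eqref{slide}. Finally, $\Psi_{\overline\Sigma}\doteq\theta^{\otimes n}\Psi_\Sigma$ follows from Definition \ref{crossing} $ii)$.

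\emph{Step 4: nonvanishing and smoothness.} In the situation of Lemma \ref{deform},
\begin{equation}
\label{family}
\Psi_{\Sigma_t}\doteq\big(\pi(A_{1,t})\otimes\dots\otimes\pi(A_{n,t})\big)\Psi_{\Sigma^-}.
\end{equation}
The operator in brackets is injective by \eqref{polar}. So in a connected family either all the vectors $\Psi_{\Sigma_t}$ vanish, or none does.

We prove $\Psi_\Sigma\neq0$ by induction on the genus. In genus zero, contraction with $\Omega$ in all factors but one gives the nonzero vector of a disc. In positive genus, cut $\Sigma$ along an analytically parametrized nonseparating curve to obtain $\Sigma'$. Inserting a round annulus at the cut gives a smooth family $\Sigma_r$, $0<r\leq1$, with $\Sigma_1=\Sigma$. Its vector is the contraction of $r^D\Psi_{\Sigma'}$. As $r\to0$ this tends to the pairing of $\Psi_{\Sigma'}$ with $\Omega\otimes\Omega$ in the two new factors. The limit is the vector of a surface of lower genus with nonempty boundary, so it is nonzero. Hence $\Psi_{\Sigma_r}\neq0$ for small $r$, and therefore for $r=1$.

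The lines $\LL_\Sigma=\C\Psi_\Sigma$ now satisfy $i)$--$iii)$ of Definition \ref{defcft}. Axiom $iv)$ follows from \eqref{family} and Theorem \ref{ann} $iii)$.

\emph{Step 5: recovering $G$.} Let a unitary conformal field theory be given, and let $\Sigma$ have genus zero. We first check that $\LL_\Sigma$ pairs nontrivially with $\Omega^{\otimes n}$. Sewing in all caps but one reduces this to a disc. A disc can be written as $A_f^t\cup\D$ with $f$ univalent, and $(\pi(f)^t\Omega,\Omega)=1$. So there is a unique $\Psi_\Sigma\in\LL_\Sigma$ with $(\Psi_\Sigma,\Omega^{\otimes n})=1$.

Regard $\Psi_\Sigma$ as a multilinear form. By the sewing axiom and $\pi(f)\Omega=\Omega$, replacing a cap $\phi$ by $\phi\circ f$ applies $\pi(f)$ to the corresponding argument. For insertions $\phi_\nu[a_\nu]$, choose $s$ so small that the maps $\phi_\nu(sz)$ are the caps of a surface $\Sigma$, and put
\[
G(\phi_1[a_1],\dots,\phi_4[a_4]):=(\Psi_\Sigma,s^{-D}a_1\otimes\dots\otimes s^{-D}a_4).
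\]
This is well defined, because $\pi(f)=R(f)$ when $f(0)=0$. It is real analytic, because $\pi(x+sz)a=e^{xL_{-1}+\bar x\bar L_{-1}}s^Da$ is real analytic in $x$ near $0$. Properties $i)$ and $ii)$ of Definition \ref{crossing} follow from the normalization, sewing and unitarity axioms. Property $iv)$ is the sewing of two pairs of pants along the unit circle. Sewing $A_f$ to the unit circle gives \eqref{univ}. Differentiating \eqref{univ} along inward pointing polynomial vector fields, which span all polynomial vector fields, gives the Ward identity.

Thus $G$ is a unitary solution with $\Psi_P\in\LL_P$. It is the only one, since the lines $\LL_P$ and the condition $G_P(\Omega,\Omega,\Omega)=1$ determine the three-point functions, and these determine $G$.
\end{proof}

\subsection{The WZW-model and other rational theories}
A vertex operator algebra is strongly rational if it is simple, self-dual, rational, $C_2$-cofinite and of CFT type. To apply Theorem \ref{main} to the full field algebras of Huang and Kong, we have to equip them with an inner product. For diagonal models this question was considered in \cite{Gui19}.

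\begin{theorem}
\label{rational}
Let $V_L$ and $V_R$ be unitary strongly rational vertex operator algebras. Let $F$ be a conformal full field algebra over $V_L\otimes V_R$, with a nondegenerate invariant bilinear form and a one-dimensional space of weight $(0,0)$. If $F$ is modular invariant in the sense of \cite{HK10}, then its correlation functions are those of a unitary conformal field theory.
\end{theorem}
\begin{proof}
Put $W=V_L\otimes V_R$. We use four known results.
\begin{itemize}
\item[$a)$] All irreducible $W$-modules are unitarizable and the canonical forms on their fusion products are positive, so that they form a unitary fusion category \cite{OAI}. For lattice and affine algebras this was known earlier, see \cite{Gui21,Ten24} and the references there.
\item[$b)$] For real $x>0$ the full vertex operator $Y(\cdot,x)$ is an intertwining operator of $W$, and makes $F$ a Frobenius algebra in this category \cite{Kon}. By our hypothesis $W$ occurs in $F$ only once, i.e., the algebra is haploid.
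\item[$c)$] A haploid Frobenius algebra in a unitary fusion category is isomorphic to a Q-system \cite{CGGH}. This provides an inner product on $F$, for which $F$ is a unitary $W$-module.
\item[$d)$] A haploid Q-system has a reflection operator \cite[\S2]{Gui22}. Concretely, there is an antiunitary map $\theta_0:F\to F$, commuting with all $L_n$ and $\bar L_n$, such that
\[
Y(a,x)^*=Y\big(e^{x(L_1+\bar L_1)}e^{\pm i\pi D}x^{-2D}\theta_0a,\,x^{-1}\big).
\]
The sign is a matter of convention and plays no role.
\end{itemize}
Normalize the inner product and the invariant form, which is symmetric, by $\|\Omega\|=(\Omega,\Omega)=1$. Put $\theta=e^{\pm2\pi i\bar L_0}\theta_0$. This map is antiunitary and commutes with all $L_n$ and $\bar L_n$. Write
\[
\widetilde Y(a,x)=Y\big(e^{x(L_1+\bar L_1)}(-1)^{L_0-\bar L_0}x^{-2D}a,\,x^{-1}\big).
\]
Then $d)$ and the invariance of the bilinear form read
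\[
\langle Y(a,x)b,b'\rangle=\langle b,\widetilde Y(\theta a,x)b'\rangle,\qquad (Y(a,x)b,b')=(b,\widetilde Y(a,x)b').
\]
Take $b=\Omega$ and let $x\to0$. Since $\langle\Omega,\cdot\rangle=(\Omega,\cdot)$, we get $\langle a,b'\rangle=(\theta a,b')$. It follows that $\theta\Omega=\Omega$. Also $(\theta^2a,\theta b)=\langle\theta a,\theta b\rangle=\langle b,a\rangle=(a,\theta b)$, so $\theta^2=1$. Comparing the two displayed identities now gives $\theta Y(a,x)b=Y(\theta a,x)\theta b$. By rotation covariance, $\theta Y(a,z)b=Y(\theta a,\bar z)\theta b$ for all $z\neq0$.

So $F$ is a state space carrying a unitary solution of the crossing equation, as in Example \ref{voa}. The one-point case of modular invariance in \cite{HK10} says that this solution is modular, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}[``WZW-model'']
Let $V$ be a unitary strongly rational vertex operator algebra of central charge $c$, and let $\h_\lambda$ be the Hilbert space completions of its irreducible modules. Then
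\[
\h=\bigoplus_\lambda\h_\lambda\otimes\h_\lambda^*
\]
is the Hilbert space of a unitary conformal field theory of central charge $(c,c)$. This holds in particular when the $\h_\lambda$ are the irreducible positive energy representations, at a fixed positive level, of the loop group of a compact, simple, simply connected group.
\end{corollary}
\begin{proof}
The sum $\bigoplus M\otimes M'$ over the irreducible modules is a conformal full field algebra with a nondegenerate invariant form \cite{HK07}, and it is modular invariant \cite{HK10}. A vector of weight zero in a unitary module is killed by $L_{-1}$, and so generates a copy of $V$. The space of weight $(0,0)$ is therefore one-dimensional.
\end{proof}

\begin{example}
For the vertex operator algebra of a positive definite even lattice, the corollary gives the Hilbert space and central charge of the abelian WZW-model of \cite{Pos}. If $V$ is unitary, strongly rational and holomorphic, then $V$ itself is modular by \cite{Zhu}. So Theorem \ref{main} attaches a chiral theory to it, for instance to the moonshine module.
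\end{example}

\subsection{Unitary vertex operator algebras and conformal nets}
We end with a consequence of Theorem \ref{pants} that does not involve modularity. Let $V$ be any unitary vertex operator algebra with $V_0=\C\Omega$. Henriques and Tener \cite[Thm.~5.11]{HTc} proved that the following are equivalent: $V$ is strongly local in the sense of \cite{CKLW}; $V$ comes from a conformal net; and, for every $u\in V$, the map
\begin{equation}
\label{criterion}
V\to\h,\qquad v\mapsto Y\big(3^{-L_0}v,\tfrac23\big)u
\end{equation}
is bounded. Here the disc carrying $v$ touches the unit circle, so Theorem \ref{pants} does not apply directly. We reduce to it by multiple reflections, as in \cite{FILS}.

\begin{theorem}
\label{nets}
The maps \eqref{criterion} are always bounded. Hence every unitary vertex operator algebra with $V_0=\C\Omega$ is strongly local, as conjectured in \cite[Conj.~8.18]{CKLW}.
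\end{theorem}
\begin{proof}
For a vertex operator algebra, $G$ and $\xi$ are defined for any number of insertions, and Lemma \ref{cov} holds with the same proof. We transport them to the half plane $\HH=\{\re w\geq0\}\cup\{\infty\}$ by $w=(1+z)/(1-z)$. The reflection $\iota$ becomes $\kappa$. The map $z\mapsto(z+2)/3$ becomes $w\mapsto3w+2$, and $w\mapsto3w$ acts unitarily. So we must show, for a fixed insertion $\bu$ at $1$ and all insertions $\bv$ at $3$, that
\[
\|\xi(\bu,\bv+2)\|\leq C\|\xi(\bv)\|.
\]
Here $+2$ denotes translation. By linearity we may assume that $\bu$ is fixed by the reflection $w\mapsto2-\bar w$. Put
\[
\zeta_n:=\xi(\bu,\bu+2,\dots,\bu+2n-2,\bv+2n),\qquad\zeta_0=\xi(\bv).
\]
By \eqref{gram} and translation invariance, $\langle\zeta_n,\zeta_{n'}\rangle$ depends only on $n+n'$. Hence $\|\zeta_n\|^2\leq\|\zeta_0\|\,\|\zeta_{2n}\|$, and $\|\zeta_1\|\leq\|\zeta_0\|^{1-1/n}\|\zeta_n\|^{1/n}$ whenever $n$ is a power of $2$. It therefore suffices to prove
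\begin{equation}
\label{chain}
\|\zeta_n\|\leq C_{\bv}C^n,\quad\text{with $C$ independent of $\bv$ and $n$.}
\end{equation}

For $t\geq0$ and $s=e^{-t}$, consider
\[
f_t(w)=w+t+\log\frac{w+s}{w+1}.
\]
This is a univalent map $\HH\to\HH$, since $\re f_t'>0$ and $|w+s|\geq s|w+1|$. We have $f_0=\mathrm{id}$ and $\dot f_t=f_t'X_t$, where
\[
X_t(w)=\frac{w(w+1)}{w^2+(1+s)w+1},\qquad\frac1{X_t(w)}=1+\frac1w-\frac{1-s}{w+1}.
\]
The second formula shows that $X_t\partial_w$ points weakly inwards. The first shows that these vector fields form a bounded family, holomorphic in a fixed neighbourhood of $\HH$. By Theorem \ref{ann} $i)$, $\|\pi(f_t)\|\leq e^{Ct}$.

Take $t=2n$. The map $f_t$ is increasing on the positive real axis, with $f_t(s)<1$ and $f_t(4)>t+3$. So the $n+1$ centres in $\zeta_n$ are the images of points $s<x_1<\dots<x_{n+1}<4$. On $[s,4]$ we have
\[
\frac12\leq xf_t'(x)=\frac{x^2}{x+1}+\frac{x}{x+s}\leq5,
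\]
and each $x^pf_t^{(p)}(x)$, $p\geq1$, is bounded uniformly in $t$. This has two consequences. First, $x_j/x_{j+1}\leq\rho^2$ with $\rho=e^{-1/5}$. Second, the preimages of the insertions have the form $(x_j(1+z))[u_j]$, where $u_1,\dots,u_n$ lie in a bounded subset of a finite dimensional subspace of $V$ that depends only on $\bu$. The same holds for $u_{n+1}$, with $\bv$ in place of $\bu$.

By \eqref{univ}, $\zeta_n=\pi(f_t)\zeta_n'$, where $\zeta'_n$ is the vector defined by these preimages. By \eqref{gram}, $\|\zeta_n'\|^2$ is a correlation function with insertions at the points $\pm x_j$. Expanding it along circles around the origin gives
\[
\|\zeta'_n\|^2=\big(\Omega,\,B_{n+1}r_n^DB_n\cdots r_1^DB_1\Omega\big),\qquad r_j=\frac{x_j}{\rho^2x_{j+1}}\leq1,
\]
where
\[
(b,B_ja)=G\big(z[\rho^Da],\,(1+z)[u_j],\,(-1-z)[\theta u_j],\,I[\rho^Db]\big).
\]
After shrinking the two middle charts, this is the amplitude of one fixed sphere with four holes. By Proposition \ref{cut} and Theorem \ref{pants}, $\|B_j\|\leq C$ for $j\leq n$ and $\|B_{n+1}\|\leq C_{\bv}$. This proves \eqref{chain}.
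\end{proof}

\appendix
\section{The semigroup of annuli}
\label{annuli}

\subsection{The representation}
Following \cite{HTa}, an \emph{annulus} is the closed region between two nested smooth parametrized Jordan curves, up to isomorphism. The inner curve is incoming and the outer one is outgoing. The curves may touch; if they do not, the annulus is \emph{thick}. A thick annulus becomes a surface in our sense after composing its incoming parametrization with $I$. Annuli form a semigroup under sewing, and the completely thin ones are the diffeomorphisms of the circle.

Every annulus has a \emph{framing}. This is a smooth family of parametrized curves $h_t$, $0\leq t\leq t_0$, moving weakly outwards from the incoming to the outgoing boundary. It defines complex vector fields $X_t=-\partial_th_t/\partial_zh_t$ on the circle. On a state space the operators $T(X)$ satisfy the bound \cite{GW}
\begin{equation}
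\label{energy}
\|T(X)\eta\|\leq C\|X\|_{C^3}\|(1+D)\eta\| .
\end{equation}

\begin{theorem}[\cite{GW,Ner,HTa}]
\label{ann}
For every framed annulus $A$ there is a bounded operator $\pi(A)$ on $\h$, the evolution operator of the equation $\dot\eta_t=T(X_t)\eta_t$. Every $C^1$ solution with values in the domain of $D$ satisfies $\eta_{t_0}=\pi(A)\eta_0$. Moreover:
\begin{itemize}
\item[$i)$] $\|\pi(A)\|\leq\exp\int C(X_t)\,dt$, where $C(X)$ is bounded on bounded sets of smooth vector fields,
\item[$ii)$] up to a nonzero scalar, $\pi(A)$ is independent of the framing, satisfies $\pi(A\cup B)\doteq\pi(A)\pi(B)$, and is unitary if $A$ is a diffeomorphism,
\item[$iii)$] on a smooth family of thick annuli, $\pi$ can locally be normalized so as to be smooth in operator norm.
\end{itemize}
\end{theorem}

For one copy of the Virasoro algebra, existence and $ii)$ are the main result of \cite{HTa}. The bound $i)$ is the quantum energy inequality \cite{FH} used there; it depends on the central charge but not on the lowest weight. A state space is an orthogonal sum of products $L(c,h)\otimes L(\bar c,\bar h)$. On each of these we take the tensor product of the operators of $A$ and of its mirror image. The bound $i)$ is uniform over the summands, and a change of framing multiplies all summands by the same scalar because $h-\bar h\in\Z$.

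A thick annulus is a round one with reparametrized boundaries, so
\begin{equation}
\label{polar}
\pi(A)\doteq\pi(\sigma)\,r^D\,\pi(\sigma')
\end{equation}
with $0<r<1$ and diffeomorphisms $\sigma,\sigma'$. In a smooth family these data can locally be chosen smoothly. Diffeomorphisms act smoothly on smooth vectors \cite{GW,TL}, and $r^{D/2}$ maps $\h$ continuously into the smooth vectors. This gives $iii)$.

Let $A^t$ be the annulus $A$ with its boundaries interchanged and both parametrizations composed with $I$. The transpose of $L_n$ for the form $(\,,\,)$ is $L_{-n}$, and likewise for $\bar L_n$. Reversing the framing therefore gives $\pi(A)^t\doteq\pi(A^t)$.

\subsection{Univalent maps}
\label{univalent}
A univalent map $f:\D\to\D$ defines the annulus $A_f$ bounded by $f(S^1)$ and $S^1$. Reparametrizing a framing by Riemann maps, we may take it to consist of univalent maps $h_t:\D\to\D$ with $h_0=f$ and $h_1=\mathrm{id}$. The vector fields $X_t$ are then holomorphic on $\D$, so $T(X_t)\Omega=0$. We write $\pi(f)$ for the resulting operator. It is the multiple of $\pi(A_f)$ that fixes $\Omega$. Hence $\pi(f\circ g)=\pi(f)\pi(g)$, and $\pi(f)$ is unitary when $f$ is an automorphism of $\D$. If $f(0)=0$ we can choose $h_t(0)=0$. The evolution equation then preserves each $F_\Lambda$, and $\pi(f)=R(f)$ on $F$.

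\begin{thebibliography}{CGGH}
\bibitem[Adv]{Adv} A. Adve, \emph{A converse theorem for hyperbolic surface spectra and the conformal bootstrap}, arXiv:2509.17935.
\bibitem[AMT]{AMT} M. S. Adamo, Y. Moriwaki and Y. Tanimoto, \emph{Osterwalder--Schrader axioms for unitary full vertex operator algebras}, arXiv:2407.18222.
\bibitem[CGGH]{CGGH} S. Carpi, T. Gaudio, L. Giorgetti and R. Hillier, \emph{Haploid algebras in $C^*$-tensor categories and the Schellekens list}, Comm. Math. Phys. \textbf{402} (2023).
\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, \emph{From vertex operator algebras to conformal nets and back}, Mem. Amer. Math. Soc. \textbf{254} (2018).
\bibitem[DGT]{DGT} C. Damiolini, A. Gibney and N. Tarasca, \emph{On factorization and vector bundles of conformal blocks from vertex algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).
\bibitem[DW]{DW} C. Damiolini and L. Woike, \emph{Modular functors from conformal blocks of rational vertex operator algebras}, arXiv:2507.05845.
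\bibitem[FH]{FH} C. Fewster and S. Hollands, \emph{Quantum energy inequalities in two-dimensional conformal field theory}, Rev. Math. Phys. \textbf{17} (2005).
\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, \emph{On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. \textbf{104} (1993).
\bibitem[FILS]{FILS} J. Fr\"ohlich, R. Israel, E. Lieb and B. Simon, \emph{Phase transitions and reflection positivity I}, Comm. Math. Phys. \textbf{62} (1978).
\bibitem[GKRV]{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes and V. Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.
\bibitem[Gui19]{Gui19} B. Gui, \emph{Unitarity of the modular tensor categories associated to unitary vertex operator algebras II}, Comm. Math. Phys. \textbf{372} (2019).
\bibitem[Gui20]{Gui20} B. Gui, \emph{Convergence of sewing conformal blocks}, arXiv:2011.07450.
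\bibitem[Gui21]{Gui21} B. Gui, \emph{Categorical extensions of conformal nets}, Comm. Math. Phys. \textbf{383} (2021).
\bibitem[Gui22]{Gui22} B. Gui, \emph{Q-systems and extensions of completely unitary vertex operator algebras}, Int. Math. Res. Not. (2022), arXiv:1908.03484.
\bibitem[GW]{GW} R. Goodman and N. Wallach, \emph{Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$}, J. Funct. Anal. \textbf{63} (1985).
\bibitem[Ham]{Ham} R. Hamilton, \emph{Deformation of complex structures on manifolds with boundary I}, J. Differential Geom. \textbf{12} (1977).
\bibitem[Hat]{Hat} A. Hatcher, \emph{Pants decompositions of surfaces}, arXiv:math/9906084.
\bibitem[HaT]{HaT} A. Hatcher and W. Thurston, \emph{A presentation for the mapping class group of a closed orientable surface}, Topology \textbf{19} (1980).
\bibitem[HK07]{HK07} Y.-Z. Huang and L. Kong, \emph{Full field algebras}, Comm. Math. Phys. \textbf{272} (2007).
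\bibitem[HK10]{HK10} Y.-Z. Huang and L. Kong, \emph{Modular invariance for conformal full field algebras}, Trans. Amer. Math. Soc. \textbf{362} (2010).
\bibitem[HT25]{HTa} A. Henriques and J. Tener, \emph{Integrating positive energy representations of the Virasoro algebra}, arXiv:2506.08684.
\bibitem[HT26a]{HTb} A. Henriques and J. Tener, \emph{A genus zero functorial CFT associated to the vacuum sector of a conformal net}, arXiv:2608.24437.
\bibitem[HT26b]{HTc} A. Henriques and J. Tener, \emph{Integrable VOAs}, arXiv:2612.14770.
\bibitem[Hua]{Hua} Y.-Z. Huang, \emph{Two-dimensional conformal geometry and vertex operator algebras}, Progr. Math. \textbf{148}, Birkh\"auser, 1997.
\bibitem[Kon]{Kon} L. Kong, \emph{Full field algebras, operads and tensor categories}, Adv. Math. \textbf{213} (2007).
\bibitem[MS]{MS} G. Moore and N. Seiberg, \emph{Classical and quantum conformal field theory}, Comm. Math. Phys. \textbf{123} (1989).
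\bibitem[Ner]{Ner} Yu. Neretin, \emph{Holomorphic extensions of representations of the group of diffeomorphisms of the circle}, Math. USSR Sb. \textbf{67} (1990).
\bibitem[OAI]{OAI} OpenAI, \emph{Strongly rational unitary vertex operator algebras and conformal nets}, preprint, September 2026, github.com/openai/math.
\bibitem[Pos]{Pos} H. Posthuma, \emph{The Heisenberg group and conformal field theory}, arXiv preprint, 2007, revised 2009.
\bibitem[Seg]{Seg} G. Segal, \emph{The definition of conformal field theory}, in: Topology, geometry and quantum field theory, London Math. Soc. Lecture Note Ser. \textbf{308}, 2004.
\bibitem[Son]{Son} H. Sonoda, \emph{Sewing conformal field theories II}, Nuclear Phys. B \textbf{311} (1988).
\bibitem[Ten17]{Ten17} J. Tener, \emph{Construction of the unitary free fermion Segal CFT}, Comm. Math. Phys. \textbf{355} (2017).
\bibitem[Ten24]{Ten24} J. Tener, \emph{Fusion and positivity in chiral conformal field theory}, Geom. Funct. Anal. \textbf{34} (2024).
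\bibitem[TL]{TL} V. Toledano Laredo, \emph{Integrating unitary representations of infinite-dimensional Lie groups}, J. Funct. Anal. \textbf{161} (1999).
\bibitem[Zhu]{Zhu} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996).
\end{thebibliography}
\end{document}
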